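\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Prob}{{\sf P}}
\newcommand{\E}{{\sf E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title{Choice numbers and chromatic numbers\\ of dense random graphs nearly coincide}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The choice number of a graph is the least $k$ such that the graph can be properly colored from every assignment of lists of $k$ colors to its vertices. Kahn proved that the choice number of $G(n,\frac12)$ is asymptotically equal to its chromatic number; his argument bounds their difference by $n^{1-o(1)}$. We prove that with high probability the difference is at most $n^{1/7}$, and that it is at most polylogarithmic for an explicit set of $n$ of lower density greater than $0.84$. Consequently, the known sharp estimates for the location and for the concentration interval of the chromatic number also hold for the choice number.
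\end{abstract}

\section{Introduction}

\textit{A list assignment} $L$ gives every vertex $v$ of a graph $G$ a set $L(v)$ of colors, and \textit{an $L$-coloring} is a proper coloring in which every vertex gets a color from its list. \textit{The choice number} $\ch(G)$ is the least $k$ such that an $L$-coloring exists whenever all lists have size $k$.

Identical lists show that $\ch(G)\ge\chi(G)$. The two parameters can be far apart, since bipartite graphs have unbounded choice number. In the paper where they proved this, Erd\H{o}s, Rubin and Taylor \cite{ERT} asked about the choice number of almost all graphs, that is, of \textit{the random graph} $G(n,\frac12)$, a uniformly random graph on $[n]=\{1,\ldots,n\}$. We write \textit{whp} for ``with probability tending to $1$'', $\log$ for the binary logarithm and $\ln$ for the natural one.

Some coloring parameters of $G(n,\frac12)$ are understood far beyond their first-order asymptotics. Demidovich and Zhukovskii \cite{DZ} located the clique chromatic number up to an additive $O(\log\log n)$. For the chromatic number, Heckel \cite{H} sharpened the theorem of Bollob\'as \cite{B} by showing that whp
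\begin{equation}\label{heckel}
\chi\left(G\left(n,\tfrac12\right)\right)=k_0+o\left(\frac n{\log^2n}\right),\qquad k_0:=\frac n{2\log n-2\log\log n-2}.
\end{equation}
It is concentrated in an interval of length $\omega\sqrt n/\log n$ for every $\omega\to\infty$ (Alon, see \cite{S}). Heckel and Riordan \cite{HR} proved that, for $c<\frac12$, no sequence of intervals of length $n^c$ contains it whp.

Much less is known about the choice number. Alon \cite{A1} proved that it is $o(n)$ whp, and Kahn (see \cite{A2}) proved that it is $(1+o(1))\chi$; see \cite{AKS,K} for sparser random graphs. Kahn's greedy argument gives $\ch-\chi=O(n\log\log n/\log^2n)$, and we are not aware of a better bound. To state our result, put
$$\alpha_0=2\log n-2\log\log n+2\log(e/2)+1,$$
the usual approximation to the independence number, and let $\theta(n)$ be the fractional part of $\alpha_0$.

\begin{theorem}\label{main}
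Let $G=G(n,\frac12)$. Whp
$$\chi(G)\le\ch(G)\le\chi(G)+n^{1/7}.$$
Moreover, there is a constant $C$ such that, along the integers $n$ with $\frac18\le\theta(n)<0.99$, whp
$$\ch(G)\le\chi(G)+(\log n)^C.$$
\end{theorem}

The integers in the second statement have lower density $1-\frac{1-2^{-0.0675}}{1-2^{-1/2}}>0.84$. The results quoted above now transfer directly.

\begin{corollary}
Whp $\ch(G(n,\frac12))=k_0+o(n/\log^2n)$. For every $\omega\to\infty$, some sequence of intervals of length $\omega\sqrt n/\log n$ contains $\ch(G(n,\frac12))$ whp. For $c<\frac12$, no sequence of intervals of length $n^c$ does.
\end{corollary}

Since $\chi$ can fluctuate by $n^{1/2-o(1)}$, Theorem \ref{main} cannot be proved by comparing both parameters with a deterministic function. We compare them with a random one, a weighted count $Z$ of the ways to choose the color classes of the two largest sizes. The heuristic that these sizes govern the fluctuations of $\chi$ is due to Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith (see \cite{HR}). In Section \ref{lower} we show that a coloring can exist only if $Z$ is not too small.

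Section \ref{upper} contains the main work. Lemma \ref{key} gives a robust converse: if $Z$ is large, then there are many well-mixed near-colorings, even after an adversary removes some color classes. As in \cite{DZ}, a union bound over all choices of the adversary is too expensive, and we reduce them to a small family first. The colors that are missing from many lists are placed on large independent sets (Sections \ref{greedy} and \ref{unpopular}). The other colors are matched to the classes of a near-coloring of the rest (Section \ref{popular}). Lemma \ref{key} is proved in Section \ref{keyproof} by planting and resampling. This device goes back to Achlioptas and Coja-Oghlan \cite{AC}, and we use the form given to it by Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ} in their proof of the spread lemma. Our profile and overlap computations are modeled on \cite{H,HP,HR}.

\medskip
Let us fix the notation. The complement of $G=G(n,\frac12)$ has the same distribution, so \textit{from now on color classes are cliques of $G$}, and $\chi$ and $\ch$ refer to this convention. A family of sets is identified with the graph formed by the pairs inside its members, and $e(\cdot)$ is the number of edges. We write $G|_V$ for an induced subgraph and $O^*(x)$ for $O(x(\log n)^{O(1)})$. Put
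$$a=\lfloor\alpha_0-0.99\rfloor,\quad \beta=\alpha_0-a-1\in[-0.01,0.99),\quad \kappa=\frac na,\quad K=\lceil\log^{2/3}n\rceil,\quad c_0=\frac{\ln2}2 .$$
Thus $\beta=\theta$ if $\theta<0.99$. Also $2^a=\Theta(n^2/\log^2n)$, $\kappa\ln n=(c_0+o(1))n$ and $a-n/k_0=1/c_0-\beta$. \textit{The deficit} of a set $C$ is $a-|C|$. The expected number $\mu_u=\binom nu2^{-\binom u2}$ of $u$-cliques satisfies
\begin{equation}\label{mu}
\mu_{a-i}=n^{1+\beta+i+o(1+|i|)},\qquad -2\le i\le K.
\end{equation}
Finally, set
$$(w_0,\Lambda)=\begin{cases}(0.885,\ 1),&\beta>0.36,\\ (0.96,\ 1),&\frac18\le\beta\le0.36,\\ (0.999-0.7\max\{\beta,0\},\ n^{0.1425}),&\beta<\frac18.\end{cases}$$
Since $w_0^{-a}\le n^{2\log(1/w_0)}$, we have
\begin{equation}\label{w0}
w_0^{-a}\le n^{0.355},\qquad n^{-\beta}w_0^{-a}\le\Lambda n^{-0.0001}.
\end{equation}
We prove that whp $\ch\le\chi+O^*(\Lambda)$, which gives Theorem \ref{main}.

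\section{Lower bound on the chromatic number}\label{lower}

Let $d_u=u!\,2^{\binom u2}$. The expected number of partitions of a fixed $N$-set into cliques with \textit{profile} $(k_u)$, that is, with $k_u$ classes of size $u$, is $N!/\prod_uk_u!\,d_u^{k_u}$. If there are $\Theta(\kappa)$ classes $C$, with deficits in $[-1,K]$, then this number equals
\begin{equation}\label{count}
e^{o(n)}\,\frac{N!}{n^N}\prod_C\frac{\mu_{|C|}}n .
\end{equation}
For $0.88n\le N\le n$ and $h$ such that the mean deficit $\bar d=a-N/h$ lies in $[1.5,4]$, define
$$\zeta(N,h)=N!\,\max\Big\{\prod_{u<a}\Big(\frac e{x_ud_u}\Big)^{x_u}:\ x_u\in\mathbb R_{\ge0},\ \sum_ux_u=h,\ \sum_uux_u=N\Big\}.$$

\begin{claim}\label{profile}
(i) The maximizer is $x_u=e^{\xi+\nu u}/d_u$, where $-\xi=(1+o(1))a\ln n$. If this formula is used for all $u$, then $x_{a-i}=(1+o(1))x_a\rho^i2^{-i(i-1)/2}=\Theta(\kappa)$ for every fixed $i\ge-1$, where $\rho=\Theta(1)$.

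(ii) There is an integer profile with $h$ classes and $N$ vertices whose expected number of clique partitions is $e^{\pm O^*(1)}\zeta(N,h)$, and in which any $g$ classes have total deficit at most $g\big(\bar d+\sqrt{3\ln(h/g)}+o(1)\big)$.

(iii) For $b\in\{a,a+1\}$,
\begin{equation}\label{ratios}
\frac{\zeta(N-1,h)}{\zeta(N,h)}=n^{1+o(1)},\quad
\frac{\zeta(N,h+1)}{\zeta(N,h)}=n^{(1+o(1))a},\quad
\frac{\zeta(N-b,h-1)}{\zeta(N,h)}=\Theta\Big(\frac{\kappa}{\mu_b(N/n)^b}\Big).
\end{equation}
Parts (i) and (ii) remain true if the size $a$ is also allowed in the definition of $\zeta$.
\end{claim}

This claim and the later ones are direct computations, and we prove them in the Appendix.

Call a pair $(V,k)$ \textit{admissible} if $V\subseteq[n]$, $|V|\ge(1-10^{-4})n$ and $\big||V|/k-n/k_0\big|\le10^{-3}$. \textit{A packing} is a family $M$ of disjoint subsets of $V$ of sizes $a$ and $a+1$ that covers at most $(1-w_0-10^{-4})n$ vertices and has at most $\kappa/a$ members of size $a+1$. Let $W(M)$ be the set of uncovered vertices of $V$, and let $\zeta(M)=\zeta(|W(M)|,k-|M|)$. Here $w=|W(M)|/n\ge w_0$, and the mean deficit satisfies
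\begin{equation}\label{mean}
1.89\le\bar d\le3.3,\qquad c_0(\beta+\bar d)\le1.002/w .
\end{equation}
\textit{A completion} of $M$ is a partition $\tau$ of $W(M)$ with the profile from Claim \ref{profile}(ii), and then $M\cup\tau$ is \textit{a regular partition}. Its \textit{small} classes are those of $\tau$. For a graph $H$ on $V$, put
$$Z_k(H)=\sum_{\text{packings }M\subseteq H}\zeta(M).$$
This is a positive increasing function of $H$.

\begin{lemma}\label{first}
Whp $([n],\chi)$ is admissible and $Z_\chi(G)\ge n^{-a-2}$.
\end{lemma}

\begin{proof}
Admissibility follows from \eqref{heckel}. Whp $G$ has no $(a+2)$-clique and at most $n^{0.991}$ cliques of size $a+1$. Put $x=1-w_0-2\cdot10^{-4}$. We first show that whp every optimal coloring has at most $x\kappa$ classes of size $a$, so that its classes of size at least $a$ form a packing. Here and below,
$$\psi(z)=-\frac1z\int_0^z\ln(1-z')\,dz'\in[z/2,z].$$

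Let $\beta<\frac18$. The expected number of families of $\lceil x\kappa\rceil$ disjoint $a$-cliques is $\exp\big(xn(c_0\beta-\psi(x))+o(n)\big)$. It tends to $0$, because $x\ge2c_0\beta+0.0008$.

Let $\beta\ge\frac18$. Denote by $\chi_a$ the least number of colors in a coloring with classes of size at most $a$, and by $k_*$ the least $k$ for which the expected number of such partitions into $k$ classes is at least $1$. Heckel and Panagiotou \cite[Theorem 1.2]{HP} proved that whp $\chi_a=k_*+O(n^{0.99})$ whenever $n^{1.1}<\mu_a<n^{2.9}$. Hence whp $|\chi-k_*|\le n^{0.995}$.

Take the maximizer $(x_u)$ for $N=n$ and $h=k_*-1$ with the size $a$ allowed. The logarithm of the corresponding $\zeta$ is $\ln n!-\xi h-\nu n+\sum_{u\le a}x_u$, and it is at most $O^*(1)$ by Claim \ref{profile}(ii). For any profile $(k_u)_{u\le a+1}$ of $[n]$ with $k$ classes, the logarithm of the expected number of clique partitions is at most
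$$\ln n!-\xi k-\nu n+\sum_uk_u\ln\frac{ex_u}{k_u}\le O^*\big(1+|k-h|+k_{a+1}\big)-\Big(k_a\ln\frac{k_a}{x_a}-k_a+x_a\Big).$$
There are $n^{O(a)}$ profiles. So whp every optimal coloring has $k_a\le x_a+10^{-4}\kappa$.

The distribution on $i\ge0$ proportional to $\rho^i2^{-i(i-1)/2}$ must have mean $1/c_0-\beta+o(1)$. Its mean increases with $\rho$, and its mass at $0$ decreases. For $\rho=4$ the mean is below $2.52<1/c_0-0.36$ and the mass is below $0.039$. For $\rho=2.45$ the mean is below $1.87<1/c_0-0.99$ and the mass is below $0.112$. Thus $k_a\le x\kappa$ in both ranges of $\beta$.

Now fix an admissible $k$ and put $z=n^{-a-2}$. The expected number of partitions of $W(M)$ into $k-|M|$ cliques of size less than $a$ is at most $n^a\zeta(M)$. The event $Z_k\le z$ is decreasing. By Harris's inequality, the probability that it holds and some packing of $G$ extends by such a partition is at most
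$$\sum_M\Prob(M\subseteq G,\ Z_k\le z)\,n^a\zeta(M)=n^a\,\E[Z_k;\,Z_k\le z]\le n^{-2}.$$
It remains to sum over $k$.
\end{proof}

\section{Upper bound on the choice number}\label{upper}

\subsection{Well-mixed colorings}

Fix a large constant $A$, to be specified in Section \ref{unpopular}. Put $\gamma=e^{-2A}/4$ and $m=a^{14}$.

\begin{definition}
A sequence $\sigma_1,\ldots,\sigma_m$ of partitions of $V$ has
\begin{itemize}
\item Property \textbf{M1} if, for every set $X$ with $|X|\le A\kappa$, all but at most $a^3$ of the $\sigma_i$ have at least $\gamma\kappa$ classes disjoint from $X$;
\item Property \textbf{M2} if the following holds for every collection of at most $2\kappa$ sets of size at most $A\kappa$ that covers every vertex at most $A\kappa/a$ times. For all but at most $m/10$ of the $\sigma_i$, and for any $\lceil\gamma\kappa\rceil$ sets of the collection, at most $\kappa/a^4$ classes of $\sigma_i$ meet all of these sets.
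\end{itemize}
\end{definition}

\textit{A clique family} is a family of disjoint cliques of $G$ with deficits in $[1,K]$.

\begin{lemma}\label{key}
There is an integer $t=O^*(\Lambda)$, $t\ge\log^3n$, such that whp the following holds. Let $\D$ be any clique family, $\ell$ its total deficit and $V=[n]\setminus\bigcup\D$. Suppose that $(V,k)$ is admissible and $Z_k(G|_V)\ge n^{24\ell}e^t$. Then there are partitions $\sigma_1,\ldots,\sigma_m$ of $V$ into $k$ classes that have Property \textbf{M1} and contain altogether at most $16\ell\ln n+t$ classes that are not cliques. If $\zeta(|V|,k)\ge n^{24\ell}e^t$, then they can be chosen to have Property \textbf{M2} as well.
\end{lemma}

We prove Lemma \ref{key} in Section \ref{keyproof}. Until then we assume that $G$ has all the properties stated to hold whp, and argue deterministically.

\subsection{Greedy colorings}\label{greedy}

We use the standard consequence of Janson's inequality that underlies \cite{B} (see \cite[Chapter 7]{JLR}): whp
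\begin{equation}\label{janson}
\text{every $U$ with $|U|\ge n/\log^6n$ contains a clique of size $a-2\log(n/|U|)-O(1)$.}
\end{equation}

\begin{lemma}\label{cover}
Let $|R|\ge n/\log^5n$ and $0.01\le\rho\le1$. Suppose that every vertex of $R$ has a list of at least $F$ colors, and every color is in at most $\rho|R|$ of these lists. Then we can color from the lists $\big\lfloor\min\{|R|/(10a),F/(4\rho)\}\big\rfloor$ disjoint cliques in $R$, each of size $a-2\log(n/|R|)-O(1)$.
\end{lemma}

\begin{proof}
We may assume that all lists have size exactly $F$. Color the cliques one at a time, each of size less than $a$, and let $R'$ be the current uncolored set, so that $|R'|\ge0.9|R|$. The support of a color is the set of vertices of $R'$ that have it.

Start with $B=\varnothing$. While $|B|<\rho|R|/10$, take an unused color with nonempty support at least half of which lies outside $B$, and add this support to $B$. Then find a clique in $B$ by \eqref{janson} and color it with the colors just taken. Their supports have total size at most $2|B|\le2.2\rho|R|$.

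Suppose that the process gets stuck. Then the supports of the unused colors have total size at most $2F|B|\le0.2F|R|$, and those of the used colors have total size at most $0.55F|R|$. But the sum of these two numbers is $F|R'|\ge0.9F|R|$, a contradiction.
\end{proof}

\begin{lemma}\label{subsets}
For every $R$ with $|R|\ge n/\log^4n$,
$$\ch(G|_R)\le\frac{|R|}a+O\Big(\frac{|R|\log(2n/|R|)}{a^2}+\frac n{\log^4n}\Big).$$
\end{lemma}

\begin{proof}
Let $u=\lfloor a-2\log(n/|R|)\rfloor-C'$ for a large constant $C'$. We claim that lists of size $F=\lceil|R|/(20u)\rceil$ allow us to color $F$ disjoint $u$-cliques. As long as some unused color is available at an eighth of the uncolored vertices, use it on a $u$-clique. If this stops after $i<F$ steps, then Lemma \ref{cover} with $F-i$ and $\rho=\frac18$ supplies the remaining cliques.

Repeat this step on uncolored sets of sizes $0.95^j|R|$, $j=0,1,\ldots$, until fewer than $n/\log^4n$ vertices remain, and give these distinct colors. The list sizes needed in these $O(\log\log n)$ rounds sum to the stated bound. Assign every color to a random round, with probabilities proportional to the needed sizes. By Chernoff's bound, $n^{0.7}$ extra colors in every list suffice for every vertex to have enough colors in every round.
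\end{proof}

\subsection{Unpopular colors}\label{unpopular}

Put $s=10at$ and fix lists $L(v)$ of size $\chi+s$. We have to find an $L$-coloring. Call a color \textit{popular} if at most $A\kappa$ vertices miss it, and let $g\le2\kappa$ be the number of popular colors.

We use two more properties that hold whp by \eqref{mu} and Markov's inequality. First, $G$ has at most $n^{7i}$ cliques of deficit $i$ for each $i\in[K]$. Hence it has at most $n^{8\ell}$ clique families of total deficit $\ell$. Second, all but $n^{0.995}$ vertices are \textit{ordinary}, that is, lie in at most $n^{-0.99}\mu_b$ cliques of size $b$ for both $b=a$ and $b=a+1$.

Let $W\subseteq[n]$, $|W|\ge0.88n$. An unpopular color is \textit{broad} if it is in at least $0.01n$ lists of vertices of $W$, and \textit{thin} otherwise. Let $J$ be the number of broad colors and $f(v)$ the number of thin colors in $L(v)$. Put
$$r=g+J-(\chi+s),\qquad r^-=\max\{-r,0\}.$$
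A vertex $v$ misses exactly $r+f(v)$ of the popular and broad colors, so $f(v)\ge r^-$. Let $\Phi\ge0$ be the largest integer such that at least $\max\{\Phi a,\kappa/a\}$ vertices have $f(v)\ge\Phi$. The number
$$\Delta=\Delta(W)=|r|+\Phi$$
measures how far the lists are from being identical. The set $X_0=\{v:f(v)>\Phi\}$ has size at most $a\Phi+2\kappa/a$, and every vertex outside it misses at most $\Delta$ popular and broad colors.

\medskip\noindent\textbf{Thin colors.} Let $q\in(0,1]$ be a constant with $qr^-\le\kappa/50$. Suppose that some thin colors are declared available, including at least $qf(v)/2$ colors of $L(v)$ whenever $f(v)\ge\log^2n$. We claim that they can color a clique family $\D'$ of $J'$ cliques, consisting of ordinary vertices and having deficits $O(\log\log n)$, where
\begin{equation}\label{thin}
q\,(2r^-+\Phi/24)-O(\log^2n)\le J'\le4q\Delta .
\end{equation}
If $\max\{4r^-,\Phi/12\}<4\log^2n$, take $J'=0$. Otherwise take $J'=\lfloor q\max\{4r^-,\Phi/12\}\rfloor$. If the maximum is $4r^-$, apply Lemma \ref{cover} to the ordinary vertices of $W$, with $F=qr^-/2$ and $\rho=0.02$. If it is $\Phi/12$, apply it to the ordinary vertices with $f(v)\ge\Phi$, with $F=q\Phi/2$ and $\rho=1$.

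\medskip\noindent\textbf{Very different lists.} Suppose that $\Delta(W)>C_1\kappa/a$ for some $W$, where $C_1\ge1$ is a large absolute constant. Select every color independently with probability $q=10^{-6}$. By Chernoff's bound, there is an outcome in which every list has at most $q(\chi+s)+n^{0.6}$ selected colors, $q(\chi+s+r)\pm n^{0.6}$ popular and broad colors are selected, and the selected thin colors may serve as the available ones.

Color $\D'$. Then use every selected popular or broad color on a clique of size $a-O(1)$. This is possible by \eqref{janson}: we have $g+J\le100(\chi+s)$, so at most $0.005n$ vertices are ever colored. By \eqref{thin}, the number of colored vertices is at least $qa(\chi+s+\Delta/25)-O(\kappa)$. Since $\chi\ge\kappa$, Lemma \ref{subsets} shows that the remaining graph has choice number at most
$$(1-q)(\chi+s)-q\Delta/25+O(\kappa/a).$$
The implied constant does not depend on $A$. So the unselected colors finish the coloring if $C_1$ is large enough.

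\medskip\noindent\textbf{The remaining lists.} From now on $\Delta(W)\le C_1\kappa/a$ for all $W$. For every $W$ we construct a partial coloring as follows.

Declare every thin color available with probability $\frac23$. In some outcome, every $v$ with $f(v)\ge\log^2n$ has at least $f(v)/2$ available and at least $f(v)/4$ unavailable thin colors. Color $\D'$, taking $q=1$.

Take $A\ge12C_1$, so that $|X_0|\le A\kappa/2$. Every broad color is missed by at least $A\kappa/2$ vertices outside $X_0$, and therefore $J\le2a\Delta/A$. For large $A$, we can use \eqref{janson} to place the broad colors on a clique family $\D''$ of $J$ cliques in $W\setminus\bigcup\D'$, with deficits bounded by an absolute constant. We now fix $A$ so large that the total deficit $\ell$ of $\D=\D'\cup\D''$ satisfies
\begin{equation}\label{ell}
J+J'\le\ell\le10^{-6}a\Delta/C_1\le10^{-6}\kappa .
\end{equation}

Finally, let $X=\{v:f(v)\ge10(\Phi+\kappa/a^2)\}\subseteq X_0$. By Lemma \ref{subsets}, applied to a superset of $X$ if necessary, $\ch(G|_X)\le2.5(\Phi+\kappa/a^2)$. So we can color $X\setminus\bigcup\D$ with unavailable thin colors. Every vertex outside $X$ misses at most
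\begin{equation}\label{miss}
11\Delta+10\kappa/a^2
\end{equation}
popular colors.

Put $\delta=\min\{\gamma/12,10^{-4}\}$. We now choose $W$ and $k$ so that Lemma \ref{key} applies to $\D$ and $k$. By \eqref{ratios}, deleting $a-i$ vertices and one class, where $i\ge1$, decreases $\zeta$ by a factor of at most $n^{3i}$.

\medskip\noindent\textit{Case 1: $\Delta(W)>\delta\kappa/a$ for some $W$.} Take this $W$ and put
$$k=\chi-J-J'+\lceil50\ell/a\rceil+\lceil\delta\kappa/(1000a)\rceil .$$
The pair $(V,k)$ is admissible by \eqref{ell}. By \eqref{heckel}, \eqref{mu} and \eqref{count}, $\zeta(n,\chi)=e^{o(n)}$. Hence \eqref{ratios} gives $\zeta(|V|,k)\ge n^{-3\ell+49\ell}e^{\Omega(n)}$. So Lemma \ref{key} applies and gives both \textbf{M1} and \textbf{M2}.

\medskip\noindent\textit{Case 2: $\Delta(W)\le\delta\kappa/a$ for all $W$.} To every packing $M\subseteq G$ assign the family $\D''$ constructed for $W(M)$. There are at most $n^{8j}$ families of total deficit $j$. So some family, of total deficit $j$ say, is assigned to packings of total weight at least $n^{-9j-1}Z_\chi(G)$. Take $W=W(M)$ for one of these packings. They all avoid $\D''$. Therefore, with $V''=[n]\setminus\bigcup\D''$, Lemma \ref{first} gives
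$$Z_{\chi-J}(G|_{V''})\ge n^{-12\ell-a-3}.$$

Next we delete $D'=\bigcup\D'$. From every packing, remove the members that meet $D'$. The vertices of $D'$ are ordinary, so by \eqref{ratios} and \eqref{w0} the packings that lead to a given packing $M'$ have total weight at most
$$\zeta(M')\Big(1+\sum_{b\in\{a,a+1\}}n^{-0.99}\mu_b\cdot O\Big(\frac\kappa{\mu_bw_0^b}\Big)\Big)^{|D'|}\le\zeta(M')\,n^{0.37|D'|}.$$
Deleting $D'$ from $W(M')$ then multiplies $\zeta(M')$ by $n^{(1+o(1))|D'|}$. Since $|D'|=(1-o(1))aJ'$, we get $Z_{\chi-J}(G|_V)\ge n^{0.62aJ'-12\ell-a-3}$. Put
$$k=\chi-J-\lfloor0.6J'\rfloor+\lceil50\ell/a\rceil+t .$$
The pair $(V,k)$ is admissible by \eqref{ell} and $aJ'\le4\delta\kappa$. By \eqref{ratios}, $Z_k(G|_V)\ge n^{24\ell}e^t$. So Lemma \ref{key} applies and gives \textbf{M1}.

\medskip
Since $g=\chi+s+r-J$, in both cases \eqref{thin} and \eqref{ell} imply
\begin{equation}\label{slack}
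g\ge k+\Delta/50+s/2 .
\end{equation}

\subsection{Popular colors}\label{popular}

It remains to color $V\setminus X$ with popular colors. Let $\sigma_1,\ldots,\sigma_m$ be given by Lemma \ref{key}. For a popular color $c$, let $X_c$ be the set of vertices outside $X$ that miss $c$. Say that $c$ \textit{fits} a class if the class is disjoint from $X_c$, and that $c$ is \textit{poor} for $\sigma_i$ if it fits fewer than $\gamma\kappa$ classes of $\sigma_i$.

A color with $|X_c|\le\kappa/2$ is never poor. There are $O(a\Delta)$ other colors. In Case 1 this is because $g\le2\kappa$, and in Case 2 it is because each of them is missed by at least $\kappa/4$ vertices outside $X_0$. By \textbf{M1}, every color is poor for at most $a^3$ partitions. So all but $m/10$ partitions have $O(a^4\Delta/m)=o(\Delta)$ poor colors. Also, at least half of the partitions have at most $\Delta/a^3+t$ classes that are not cliques.

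Choose $\sigma=\sigma_i$ with both properties. In Case 1 the sets $X_c$ satisfy the hypothesis of \textbf{M2}, by \eqref{miss}, and we also require that $\sigma$ satisfy its conclusion.

Reserve $\lceil\Delta/200+s/4\rceil$ popular colors so that every vertex outside $X$ has at least half of them in its list. By \eqref{miss}, a random choice works. By \eqref{slack}, there are $k$ popular colors that are neither reserved nor poor. Consider the bipartite graph between them and the $k$ classes of $\sigma$ in which a color is joined to the classes it fits. Every color has degree at least $\gamma\kappa$.

In Case 2, by \eqref{miss}, every class has degree at least $k-12\delta\kappa\ge k-\gamma\kappa$. So Hall's theorem gives a perfect matching.

In Case 1, some matching misses at most $\kappa/a^4$ classes. Otherwise, by K\H{o}nig's theorem, there are a set $P$ of classes and a set $Q$ of colors with no edges between them and with $|P|+|Q|>k+\kappa/a^4$. Then $|P|>\kappa/a^4$ and $Q\ne\varnothing$. The latter gives $|P|\le k-\gamma\kappa$, and hence $|Q|>\gamma\kappa$. This contradicts \textbf{M2}.

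In every matched class that is a clique, give the matched color to the vertices outside $X$. Fewer than $\Delta/400+s/8$ vertices remain, and they get distinct reserved colors. Thus $\ch\le\chi+s=\chi+O^*(\Lambda)$, and Theorem \ref{main} follows from Lemma \ref{key}.

\subsection{Proof of Lemma \ref{key}}\label{keyproof}

\noindent\textbf{Outline of the proof.} Suppose that a non-negligible set of graphs $H$ violates the lemma. Take a random one, sample $m$ packings in it, complete them at random, and add the completions to $H$ as cliques. Given only the resulting graph $H'$, sample the whole experiment again. The new partitions consist of cliques of $H'$, and they are well mixed because they have the same distribution as the old ones. We show that they contain few of the added pairs, so they are near-colorings of $H$. The price of conditioning on a rare set of graphs is paid only once and is shared among the $m$ partitions.

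\medskip\noindent\textbf{Auxiliary statements.} Fix an admissible $(V,k)$. A family $\Gamma$ is \textit{generic} if it is a union of at most $m$ families of disjoint sets of size at most $a+1$, and
\begin{equation}\label{generic}
\sum_{C\in\Gamma}\max\{|C\cap T|-1,0\}\le|T|+K/2\qquad\text{whenever }|T|\le a+1 .
\end{equation}
A single regular partition is generic. A set is \textit{heavy} for $\Gamma$ if it has at least $a-K$ vertices in one member of $\Gamma$, and \textit{light} otherwise. For a family $\T$ of disjoint sets, let $\pi(\T)$ be the maximum, over all admissible pairs and packings, of the probability that every member of $\T$ lies inside a class of a uniformly random completion.

\begin{claim}\label{overlap}
Let $\Gamma$ be generic, and let $\Gamma^+\supseteq\Gamma$ be a graph with maximum degree at most $3m(a+1)$. Call $T$ \textup{a piece} if $2\le|T|\le a+1$ and $\Gamma^+|_T$ is connected. Put $\varphi(T)=\min\big\{\binom{|T|}2,\ e(\Gamma|_T)+a^{3/2}\big\}$.

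(i) There are at most $n^{1+o(1)}$ heavy pieces. For $n2^{-K/16}\le N\le n$,
$$\sum_{T\text{ light piece}}2^{\varphi(T)}\Big(\frac{e(a+1)}N\Big)^{|T|}=O^*(n/N^2).$$

(ii) The sum of $\pi(\T)\prod_{T\in\T}\big(e\,2^{\varphi(T)}\big)$ over all families $\T$ of disjoint pieces, at most $0.4\kappa$ of which are heavy, is at most $e^{O^*(\Lambda)}$.
\end{claim}

\begin{claim}\label{near}
Let $\sigma$ be a regular partition. The sum of $2^{-e(\tilde\sigma\setminus\sigma)}$ over all regular partitions $\tilde\sigma$ that have at least $0.38\kappa$ small classes heavy for $\sigma$ is at most $e^{O^*(1)}$. Here $\tilde\sigma\setminus\sigma$ is the difference of the two graphs.
\end{claim}

In the next two claims, $M_1,\ldots,M_m$ are arbitrary packings, $\tau_1,\ldots,\tau_m$ are their independent uniformly random completions, and $\Gamma=\tau_1\cup\ldots\cup\tau_m$.

\begin{claim}\label{random}
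The following hold whp, uniformly in the packings.

(i) $\Gamma$ is generic, and $O^*(1)$ pairs belong to more than one $\tau_j$.

(ii) If at least $0.3\kappa$ classes of $\Gamma$ have pairwise disjoint subsets of size $a-K$, then all but at most $0.01\kappa$ of them belong to the same $\tau_j$.

(iii) The partitions $M_j\cup\tau_j$ have Property \textbf{M1}. If all $M_j$ are empty, they also have Property \textbf{M2}.
\end{claim}

For a family $\sigma$ of sets, let $d(\sigma)$ be the number of its members that contain a pair of $\Gamma$.

\begin{claim}\label{tame}
For some $t_0=O^*(\Lambda)$, whp the graph $H=G|_V$ is \textup{tame} for every admissible $(V,k)$, in the following sense. For all packings $M_1,\ldots,M_m$, with probability at least $0.99$,

(i) $\sum_{M\subseteq H\cup\Gamma}\zeta(M)e^{d(M)}\le e^{t_0}Z_k(H)$, where $M$ runs over packings, and

(ii) all but at most $t_0$ classes of $\Gamma$ contain at most $a^{3/2}$ pairs that lie in $a$-cliques of $H\cup\Gamma$.
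\end{claim}

We may assume that $t_0$ exceeds the bound in Claim \ref{random}(i).

\medskip\noindent\textbf{Proof.} We prove the first statement of the lemma. For the second, repeat the argument allowing only the empty packing; then $Z_k$ is replaced by $\zeta(|V|,k)$, and Claim \ref{tame}(i) is trivial.

Fix $V$, $k$, $\ell$ and an integer $y\ge24\ell\ln n+t-1$, and put $I=(8\ell+4)\ln n$. Let $\mathcal B$ be the set of tame graphs $H$ on $V$ with $\lfloor\ln Z_k(H)\rfloor=y$ for which the required partitions do not exist. It is enough to show that
\begin{equation}\label{goal}
\Prob(G|_V\in\mathcal B)\le e^{-I}.
\end{equation}
Indeed, the expected number of clique families of total deficit $\ell$ is at most $n^{7\ell}$, the graph $G|_V$ is independent of the pairs inside $\D$, and there are at most $n^3$ choices of $(k,y)$.

Suppose that \eqref{goal} fails. Choose $H\in\mathcal B$ uniformly at random. Independently for $j\in[m]$, choose a packing $M_j\subseteq H$ with probability $\zeta(M_j)/Z_k(H)$ and then a uniformly random completion $\tau_j$. Put $\sigma_j=M_j\cup\tau_j$ and $H'=H\cup\Gamma$. With $p_0=2^{-\binom{|V|}2}$, Claim \ref{profile}(ii) shows that every outcome satisfies
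\begin{equation}\label{joint}
\Prob(H,\sigma_1,\ldots,\sigma_m)\le p_0\,e^{I-my+O^*(1)}\prod_j2^{-e(\tau_j)} .
\end{equation}
Let $(\tilde H,\tilde\sigma_1,\ldots,\tilde\sigma_m)$ be an independent sample from the conditional distribution of the outcome given $H'$, and write $\tilde\sigma_i=\tilde M_i\cup\tilde\tau_i$. It has the same distribution as the original outcome. Every $\tilde\sigma_i$ is \textit{a solution}, that is, a regular partition into cliques of $H'$.

Given $H'$ and the partitions, there are at most $\prod_j2^{e(\tau_j)}$ possible graphs $H$. With probability at least $1-1/n$, the value taken by $H'$ has probability at least $p_0/n$. In this case \eqref{joint} shows that every value of $(\tilde\sigma_1,\ldots,\tilde\sigma_m)$ has conditional probability at most
\begin{equation}\label{posterior}
e^{I-my+O^*(1)} .
\end{equation}
Call a solution \textit{far} if at most $0.4\kappa$ of its small classes are heavy for $\Gamma$, and \textit{near} otherwise.

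\medskip\noindent\textit{Near solutions.} We show that whp there are at most $e^{I+O^*(\Lambda)}$ of them. Assume Claim \ref{random}(i) and (ii). By \eqref{generic}, a class of a solution is heavy for at most one member of $\Gamma$. So for every near solution $\tilde\sigma$ there is $j$ such that at least $0.38\kappa$ of its small classes are heavy for $\tau_j$, while at most $0.01\kappa$ of its classes are heavy for any other $\tau_i$.

We bound the expected number of such solutions for a fixed $j$. At the cost of a factor $e^I$, we may run the experiment with $H$ uniform among all graphs on $V$. Condition on $\sigma_j$. Then $H$ has density proportional to $1/Z_k(H)$ on the graphs containing $M_j$. This density is decreasing. So, by Harris's inequality, any $b$ given pairs outside $M_j$ are all edges of $H$ with probability at most $2^{-b}$.

For $i\ne j$, let $\T_i$ be the family of intersections of size at least $2$ between classes of $\tilde\sigma$ and classes of $\tau_i$. All pairs of $\tilde\sigma$ outside $\sigma_j$ and these families must be edges of $H$. Given $H$, the $\tau_i$ are independent. Hence the expectation is at most
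$$\sum_{\tilde\sigma}2^{-e(\tilde\sigma\setminus\sigma_j)}\prod_{i\ne j}\ \sum_{\T_i}\pi(\T_i)\prod_{T\in\T_i}2^{\binom{|T|}2}\le e^{O^*(\Lambda)},$$
by Claim \ref{overlap}(ii), with $\tilde\sigma$ in the role of both $\Gamma$ and $\Gamma^+$, and by Claim \ref{near}. Markov's inequality gives the desired bound.

\medskip\noindent\textit{Far solutions.} Let $F\subseteq[m]$. Call a tuple $(\tilde\sigma_i)_{i\in F}$ \textit{clean} if
\begin{itemize}
\item at most $t_0$ pairs belong to more than one $\tilde\tau_i$, and
\item all but at most $t_0$ classes of the $\tilde\tau_i$ contain at most $a^{3/2}$ pairs of $\bigcup_jM_j\cup\bigcup_{i\in F}\tilde M_i$.
\end{itemize}
By Claims \ref{random}(i) and \ref{tame}(ii), the resampled tuple and all its subtuples are clean with probability at least $0.98$.

Let $Y_F$ be the sum of $\exp\sum_{i\in F}d(\tilde\sigma_i)$ over all clean tuples of far solutions. Let $\mathcal E$ be the event that $\Gamma$ is generic and
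$$Z_k(H)\le e^{y+1},\qquad \sum_{M\subseteq H\cup\Gamma}\zeta(M)e^{d(M)}\le e^{y+1+t_0}.$$
It has probability at least $0.98$. For fixed $\sigma_1,\ldots,\sigma_m$, it is decreasing in $H$. We claim that
\begin{equation}\label{far}
\E[Y_F;\,\mathcal E]\le e^{I+|F|y+O^*(\Lambda)} .
\end{equation}

Use \eqref{joint} to pass to a sum over $\sigma_1,\ldots,\sigma_m$ and an expectation over a uniformly random graph $H$. Fix the $\sigma_j$ and the packings $\tilde M_i$, $i\in F$. Condition on $M_j\subseteq H$ and $\tilde M_i\subseteq H\cup\Gamma$ for all $j$ and $i$, and put $\Gamma^+=\Gamma\cup\bigcup_jM_j\cup\bigcup_i\tilde M_i$. Let $\T_i$ be the family of nontrivial components of the graph $\tilde\tau_i\cap\Gamma^+$. Then $d(\tilde\tau_i)\le|\T_i|$. For a clean tuple, the number of pairs of $\bigcup_i\tilde\tau_i$ outside $\Gamma^+$ is at least
$$\sum_{i\in F}\Big(e(\tilde\tau_i)-\sum_{T\in\T_i}\varphi(T)\Big)-O^*(\Lambda).$$
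These pairs must be edges of $H$, and by Harris's inequality this event is negatively correlated with $\mathcal E$. By Claims \ref{profile}(ii) and \ref{overlap}(ii), summation over the $\tilde\tau_i$ therefore gives at most $e^{O^*(\Lambda)}\prod_i\zeta(\tilde M_i)e^{d(\tilde M_i)}$ times the conditional probability of $\mathcal E$.

Now undo the conditioning and sum inside the expectation. On $\mathcal E$, summation over $\tilde M_i\subseteq H\cup\Gamma$ gives at most $e^{|F|(y+1+t_0)}$. Summation of $\prod_j2^{-e(\tau_j)}$ over the $\sigma_j$ with $M_j\subseteq H$ then gives at most $e^{O^*(1)}Z_k(H)^m\le e^{my+O^*(1)}$. This proves \eqref{far}.

\medskip\noindent\textit{End of the proof.} There are $2^m=e^{O^*(1)}$ sets $F$. So, with probability at least $0.9$, we have \eqref{posterior}, the bound on near solutions, and $Y_F\le e^{I+|F|y+O^*(\Lambda)}$ for all $F$. For the resampled tuple, let $F$ be the set of indices of its far members and put
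$$S=\sum_{i\in F}d(\tilde\sigma_i)+(y-I)(m-|F|).$$
Conditionally on any original outcome with the three properties above,
$$\E\big[e^S;\text{ the tuple is clean}\big]\le e^{I-my+O^*(\Lambda)}\sum_Fe^{I+|F|y}\,e^{(m-|F|)y}\le e^{2I+O^*(\Lambda)} .$$
Hence, with positive probability, $S\le2I+O^*(\Lambda)$ and the resampled tuple satisfies Claim \ref{random}(iii). If $t=O^*(\Lambda)$ is large enough, then $y-I$ exceeds this bound on $S$. So $F=[m]$ and $\sum_id(\tilde\sigma_i)\le16\ell\ln n+t$. A class of a solution that contains no pair of $\Gamma$ is a clique of $H$. Thus the $\tilde\sigma_i$ are the required partitions for $H$, which contradicts $H\in\mathcal B$.\qed

\section{Conclusion}

We have shown that, for almost all graphs, arbitrary lists cost at most $n^{1/7}$ more colors than identical lists, and only $(\log n)^{O(1)}$ more for most $n$. We conjecture that whp $\ch(G(n,\frac12))=\chi(G(n,\frac12))$.

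Our method falls short of this for two reasons. Two unrelated colorings share about $\log^2n$ monochromatic pairs, and each shared pair may spoil a class in Section \ref{keyproof}. Moreover, for small $\theta$ the set left uncovered by the largest classes may contain far fewer than $n^2$ cliques of the next size, so two completions may share polynomially many classes. This is the reason for the factor $\Lambda$.

\section*{Appendix: proofs of the claims}

\noindent\textbf{Proof of Claim \ref{profile}.} The logarithm of the objective is concave, and Lagrange multipliers give $x_u=e^{\xi+\nu u}/d_u$. With $\rho=e^{-\nu}a2^{a-1}$ we have $x_{a-i-1}/x_{a-i}=\rho2^{-i}(1-i/a)$. The mean deficit would be at most $1+o(1)$ if $\rho\to0$, and unbounded if $\rho\to\infty$. So $\rho=\Theta(1)$. This gives the formula for $x_{a-i}$, as well as $e^\nu=n^{2+o(1)}$ and $-\xi=\nu a-\ln(x_ad_a)=(1+o(1))a\ln n$.

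The partial derivatives of $\ln(\zeta/N!)$ in $N$ and $h$ are $-\nu$ and $-\xi$. Since $\xi+\nu b=\ln(x_bd_b)$, the mean value theorem gives (iii).

Let $U,U'$ be independent with distribution proportional to $(x_u)$, for an arbitrary real $\nu$. For $j\ge0$ we have $x_{u-1}x_{u+j+1}\le2^{-j-1}x_ux_{u+j}$, so $\Prob(U-U'=j+2)\le2^{-j-1}\Prob(U-U'=j)$. Thus, given its parity, $|U-U'|$ is stochastically dominated by the absolute value of a variable with weights $2^{-j^2/4}$ on the integers of that parity. Both of these variables have second moment less than $3$. So $\mathrm{Var}\,U\le\frac32$ for every $\nu$, and hence $\ln\E e^{\lambda(U-\E U)}\le\frac34\lambda^2$ for all $\lambda$. By Jensen's inequality, conditioning on an event of probability $g/h$ changes the mean of $U$ by at most $\sqrt{3\ln(h/g)}$.

Round all $x_u$ down, and restore the two constraints by changing the numbers of classes of sizes $a-2$ and $a-3$ by $O(a^2)$. This preserves the bound on deficits up to the term $o(1)$. By Stirling's formula, it changes the logarithm of the objective by $O^*(1)$. This proves (ii).\qed

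\medskip
Note that (ii) with $g=1$ shows that all deficits in a regular partition are $O(\sqrt{\log n})=o(K)$. Below we use the following bound. If $N$ vertices are placed at random into $N$ slots, grouped into classes of size at most $a+1$, then $j$ given vertices all land in prescribed classes with probability at most
\begin{equation}\label{slots}
(a+1)^j/(N)_j\le\big(e(a+1)/N\big)^j ,
\end{equation}
where $(N)_j$ is the falling factorial.

\medskip\noindent\textbf{Proof of Claim \ref{overlap}.} A heavy piece is obtained from a member of $\Gamma$ by deleting at most $K+1$ vertices and successively adding at most $K+1$ neighbors in $\Gamma^+$. So there are at most $n(\log n)^{O(K)}=n^{1+o(1)}$ of them.

There are at most $n(\log n)^{O(r)}$ pieces of size $r$. If $T$ is light and $r=|T|\ge2a/3$, then \eqref{generic} gives
$$e(\Gamma|_T)\le\tfrac12(a-K)(r+K/2)\le\tfrac r2(a-K/4).$$
So $2^{\varphi(T)/r}\le n2^{-K/10}$, and these pieces contribute $n^{-\omega(1)}$. If $10\le r<2a/3$, then $2^{\varphi(T)/r}\le n^{2/3}$, and the contribution is $O(n^{-2})$. The sizes $r<10$ contribute $O^*(n/N^2)$. This proves (i).

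For (ii), suppose that $\T$ has $j$ heavy pieces with $b\le\min\{ja,0.4n\}$ vertices in total, and consider a completion on $N\ge w_0n$ vertices. The heavy pieces lie inside classes with probability at most
$$\frac{n^b}{(N)_b}\prod_{T\text{ heavy}}\frac{2\kappa\,(a-1)_{|T|}}{n^{|T|}},\qquad\text{where}\quad\frac{n^b}{(N)_b}\le w_0^{-b}e^{b\psi(b/(w_0n))} .$$
For $r\ge a-K$ we have $(a-1)_r2^{\binom r2}/n^r\le\binom{a-1}r/\mu_r\le n^{o(1)}/\mu_{a-1}$. After the heavy pieces are placed, at least $0.4n$ slots remain. So, by \eqref{slots} and (i), summation over the light pieces gives a factor $e^{O^*(1)}$. By \eqref{w0}, summation over the $j$ heavy pieces gives at most
$$\big(\Lambda e^{a\psi(z)}/j\big)^j,\qquad z=\min\{ja,0.4n\}/(w_0n)\le0.452 .$$
If $j\le n/a^2$, then $e^{a\psi(z)}=O(1)$, and these terms sum to at most $e^{O(\Lambda)}$. If $j>n/a^2$, then the term is at most $1$, because $e^{a\psi(0.452)}\le n^{0.79}$.\qed

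\medskip\noindent\textbf{Proof of Claim \ref{near}.} There are at most $n^2$ profiles of regular partitions, so we may fix the profile of $\tilde\sigma$. \textit{A core} is an intersection of size at least $a-K$ of a class of $\sigma$ with a class of $\tilde\sigma$. Every class contains at most one core. Let $vn$ be the number of vertices of $V$ outside the cores, and let $\eta>0$ be a small constant.

\smallskip\noindent\textit{The range $v\ge\eta$.} We treat $\tilde\sigma$ as a uniformly random partition with labeled classes, and multiply \eqref{count} by the expectation of $2^{e(\sigma\cap\tilde\sigma)}$ restricted to this range. There are $e^{o(n)}$ choices of $v$ and of the labels of the heavy classes. As in the previous proof, a heavy class of size $u$ contributes $n^{1+o(1)}/\mu_u$, the cores together contribute a further factor $n^b/(|V|)_b$ with $b=|V|-vn$, and the light intersections contribute $e^{O^*(1)}$. The total is at most
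$$e^{o(n)}\frac{(vn)!}{n^{vn}}\prod_{C\in\tilde\sigma\text{ light}}\frac{\mu_{|C|}}n .$$

Suppose that $v_1\kappa$ small and $v_2\kappa$ other classes of $\tilde\sigma$ are light, and that the small classes cover $wn$ vertices. Up to terms $o(1)$, we have $v=v_1+v_2\le0.62$ and $\lambda:=\ln(w/v_1)\ge\ln(1/0.62)$. By \eqref{mu}, \eqref{mean} and Claim \ref{profile}(ii), the logarithm of the total, divided by $n$, is at most
$$v\ln v-v+c_0\beta v_2+v_1\big(1.002/w+c_0\sqrt{3\lambda}\big)+o(1).$$
The derivative of this expression in $v_2$ is $\ln v+c_0\beta<-0.13$. At $v_2=0$ it equals
$$v_1\big(-\lambda+c_0\sqrt{3\lambda}+\ln w-1+1.002/w\big)\le v_1(-0.062+0.011).$$
So this range contributes at most $e^{-0.05\eta n+o(n)}$.

\smallskip\noindent\textit{The range $v<\eta$.} The two partitions have the same number $g\le2\eta\kappa$ of classes without a core. If $g\ge1$, put $\lambda=\ln(\kappa/g)$; if $g=0$, all expressions $n^{O(g\cdots)}$ below equal $1$. A class $C\in\sigma$ with a core loses $p_C$ vertices, and its core gains $q_C\le K+1$ new ones. Put $p=\sum p_C$ and $q=\sum q_C$. By Claim \ref{profile}(ii), the absolute deficits of the classes without a core sum to $O(g\sqrt\lambda)$ in each partition. Hence $|p-q|=O(g\sqrt\lambda)$.

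We build $\tilde\sigma$ as follows. Choose the $g$ classes of $\sigma$ without a core, in at most $n^g$ ways. Choose the lost vertices. Choose which of the freed vertices join cores, in at most $2^{q+g(a+1)}$ ways for a given $q$. It remains to form the light classes and to attach the $q$ vertices.

The light classes lie in a given set of at most $g(a+1)$ vertices. Enlarge it to size $N=ne^{-\lambda'}$, where $\lambda'=\lambda^{2/3}/30$, so that $N\ge n2^{-K/16}$. By \eqref{slots} and Claim \ref{overlap}(i), the sum of $2^{-\binom u2+e(\sigma|_T)}$ over its light $u$-subsets $T$ is at most $2\mu_ue^{-\lambda'u}$. So the light classes contribute at most $n^{O(g\sqrt\lambda)-g\lambda'}$.

A vertex that joins the core of $C$ contributes a factor $2^{-|C|+p_C}$. We have $p_Cq_C\le q_C+(K+1)\max\{p_C-1,0\}$, and $\sum_C2^{-|C|}=O(\kappa2^{-a})$ by Claim \ref{profile}(ii). So the $q$ vertices, together with the factor $2^q$ above, contribute at most
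$$z^q\prod_C2^{(K+1)\max\{p_C-1,0\}},\qquad\text{where }1/n\le z=O^*(1/n).$$
Use $z^q\le z^pn^{|p-q|}$ and sum over the lost vertices. This gives the factor
$$\prod_C\Big(1+\sum_{j\ge1}\big((a+1)z\big)^j2^{(K+1)(j-1)}\Big)\le e^{O^*(1)} .$$
The other factors multiply to $n^{O(g\sqrt\lambda)-g\lambda^{2/3}/30}$, which is at most $1$ if $\eta$ is small enough. Summation over $g$ and $q$ finishes the proof.\qed

\medskip\noindent\textbf{Proof of Claim \ref{random}.} (i) A given forest with $j\le2a$ edges lies in $\tau_i$ with probability at most $(2a/n)^j$. If \eqref{generic} fails for a set of size $r$, then this set contains forests from the $\tau_i$ with $r+\lceil K/2\rceil$ edges in total. The expected number of such configurations is at most $n^r(O^*(1)/n)^{r+K/2}=n^{-\omega(1)}$. The second statement follows from Markov's inequality.

(ii) Suppose that it fails. Then among these classes there are two groups, of $\lceil0.12\kappa\rceil$ and $\lceil0.001\kappa\rceil$ classes, that come from disjoint sets of indices $j$. There are $e^{o(n)}$ choices for the labels of these classes and for the subsets in the first group. Expose the partitions that supply the first group. The union of its subsets has at least $0.004n$ vertices in every $W(M_j)$. Now expose the vertices of the second group one at a time. Each falls into this union with conditional probability at least $0.002$, but only $o(n)$ of them may do so. This has probability $e^{-\Omega(n)}$.

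(iii) We use the bounded differences inequality for product spaces and for random permutations \cite{M}. The number of classes of $\tau_j$ with any given property changes by at most $2$ when two vertices are exchanged. So it deviates from its mean by $x$ with probability at most $2e^{-\Omega(x^2/n)}$.

The expected number of classes of $\tau_j$ that avoid a given set of size at most $A\kappa$ is at least $3\gamma\kappa$. So \textbf{M1} fails with probability at most $2^nm^{a^3}e^{-\Omega(a^3\kappa^2/n)}=o(1)$.

Suppose that \textbf{M2} fails for some collection. Pad it with empty sets to $\lfloor2\kappa\rfloor$ members, and sample $Q=a^3$ members $X_1,\ldots,X_Q$ independently. By Chernoff's bound, some sample covers every vertex at most $AQ/a$ times and has the following property. For more than $m/10$ indices $j$ there is $P_j\subseteq[Q]$, $|P_j|\ge\gamma Q/4$, such that more than $\kappa/a^4$ classes of $\tau_j$ meet all $X_i$, $i\in P_j$.

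Fix such sets $X_i$ and a set $P_j$. For $u\le a$ independent uniform vertices of $V$, the number of $i\in P_j$ such that $X_i$ contains none of them has mean $\Omega(Q)$. Each vertex changes this number by $O(Q/a)$. So it vanishes with probability $e^{-\Omega(a)}$, and the same is true for a uniform $u$-subset. The expected number of classes that meet all these $X_i$ is therefore $\kappa n^{-\Omega(1)}$. Hence \textbf{M2} fails with probability at most $2^{nQ}2^m\big(2^Qe^{-\Omega(n/a^{10})}\big)^{m/10}=o(1)$.\qed

\medskip\noindent\textbf{Proof of Claim \ref{tame}.} All the properties of $G$ used below are independent of $V$, $k$ and the packings. \textit{A near-clique} is an $a$-set with at most one non-edge of $G$. Whp there are $O^*(\mu_a)$ near-cliques.

\smallskip\noindent\textit{Step 1: whp every set of $wn$ vertices contains $O^*(\mu_aw^a+n)$ near-cliques.} The sequence $\mu_r$ is log-concave, so $\mu_r\ge n^{20}$ for $21\le r\le a-20$. The expected number of pairs of distinct near-cliques with at least three common vertices is therefore
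$$O^*\Big(\mu_a^2\sum_{r=3}^{a-1}\binom ar^2\Big/\mu_r\Big)=O^*\big(\mu_a^2/n^3+\mu_a/n\big)=o(n).$$
Discard these near-cliques. The remaining ones through a given pair are otherwise disjoint. Whp no pair lies in $300$ of them, since $O^*\big(n^2(\mu_a/n^2)^{300}\big)=o(1)$. So among those inside a given set, a fraction $\Omega(a^{-2})$ have pairwise no common pair. If $x=O^*(\mu_aw^a)$ is the expected number of near-cliques in this set, then $j$ such near-cliques exist with probability at most $x^j/j!$. This is at most $4^{-n}$ for $j\ge\max\{20x,n\}$, and the union bound over all sets applies.

\smallskip\noindent\textit{Step 2: cliques that contain a pair of $\Gamma$.} For a set $S$ of size $a$ or $a+1$, call its intersections of size at least $2$ with classes of $\Gamma$ its \textit{cells}, and let $\T_j$ be the family of cells coming from $\tau_j$. Give the configuration $(S,\T_1,\ldots,\T_m)$ the weight $\prod_j\pi(\T_j)$ if all pairs of $S$ outside the cells are edges of $G$, and the weight $0$ otherwise. In the expected total weight, the choice of $S$ contributes $\mu_{|S|}$, and a cell of size $r$ contributes at most
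$$\omega_r=2m\kappa\binom{a+1}r^2\Big/(\mu_rw_0^r).$$
By \eqref{w0}, $\omega_2+\omega_{a-1}=O^*(\Lambda/n)$ and $\sum_{r=3}^{a-2}\omega_r=O^*(\Lambda/n^2)$. Both $\mu_a\Lambda^2/n^2$ and $\mu_{a+1}\Lambda/n$ are $n^{-\Omega(1)}$. So whp $G$ is such that, with probability $1-o(1)$ over the completions, every clique of $H\cup\Gamma$ of size $a$ or $a+1$ that contains a pair of $\Gamma$ is of one of two types:
\begin{itemize}
\item[(a)] a near-clique with exactly one pair of $\Gamma$;
\item[(b)] a class of $\Gamma$ of size $a-1$ together with a common neighbor in $G$ of its vertices.
\end{itemize}
By Chernoff's bound, whp all degrees are at most $0.501n$, and for every $W$ with $|W|\ge0.88n$ at most $a^3$ vertices have more than $(\frac12+\frac1a)|W|$ neighbors in $W$. The expected number of cliques of type (b) is then $O\big(m\kappa(n2^{-a}+a^30.57^a)\big)=O^*(1)$.

\smallskip\noindent\textit{Step 3: proof of (i).} By \eqref{ratios}, allowing one more clique of type (b) multiplies the sum by at most $n^3$. So it suffices to consider packings that consist of a packing of $H$ and $j\ge0$ sets of type (a). Any $j$ given disjoint near-cliques all contain a pair of $\Gamma$ with probability at most $(O^*(1)/n)^j$. Add them to the packing one at a time. If $wn$ vertices are currently uncovered, then, by Step 1 and \eqref{ratios}, summation over the next near-clique gives the factor
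$$\frac{O^*(1)}n\cdot(\mu_aw^a+n)\cdot\frac\kappa{\mu_aw^a}=O^*(\Lambda).$$
The expectation of the sum is thus at most $Z_k(H)\sum_j(O^*(\Lambda))^j/j!$, and Markov's inequality gives (i).

\smallskip\noindent\textit{Step 4: proof of (ii).} Let $U$ be the graph of the pairs that lie in near-cliques. It has at most $n^{1.991}$ edges, so at most $2n^{0.995}$ vertices have degree above $n^{0.996}$ in $U$. Expose the vertices of a class of $\Gamma$ one at a time. Mark a vertex if it has such a high degree, or if it is adjacent in $U$ to an earlier vertex of low degree. Each vertex is marked with conditional probability at most $n^{-0.003}$. So, with probability $1-o(1)$, every class has at most $\sqrt a$ marked vertices. Every edge of $U$ inside a class has a marked end, so the class contains at most $a^{3/2}$ such edges. The $O^*(1)$ cliques of type (b) affect only $O^*(1)$ classes.\qed

\end{document}
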